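\documentclass{article}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\mc}{\mathcal}
\newcommand{\sm}{\setminus}
\newcommand{\rk}{\operatorname{rk}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Tree-representable Systems of Relations Define Their Trees:
Recognizability Equals Definability for Bounded Clique-width and in Every Arity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Orthology, paralogy and xenology are relations that a finite rule reads off a
labeled tree. If the rule inspects only the last common ancestor, the tree can
be recovered from the relations as their hierarchy of strong modules. We prove
a counterpart of this fact for all finite-state rules on vertex- and
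edge-labeled trees and for relations of any arity: a fixed formula of counting
monadic second-order logic (CMSO), with set parameters, defines an explaining
tree from the relations alone. It follows that a class of graphs of bounded
clique-width is recognizable if and only if it is CMSO-definable. This settles
the clique-width version of Courcelle's conjecture. The same equivalence holds
for all relational structures of bounded partition-width. The proof shows that
branch-decompositions of optimal width are definable for a wide class of
symmetric submodular functions, and attaches such a function to each relational
structure by means of a Hessian matrix.
\end{abstract}

\section{Introduction}

The history of a gene family is a tree that cannot be observed. What can be
estimated from data are relations between its leaves, such as orthology,
paralogy and xenology. One therefore asks which systems of relations come from a
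labeled tree, and how such a tree is obtained from them. Building on symbolic
ultrametrics \cite{BD}, Hellmuth, Stadler and Wieseke \cite{HSW} answered both
questions for relations that depend only on the event at the last common
ancestor. In their setting the clusters of the tree are the strong modules of a
2-structure. Thus a single formula about the relations tells whether a set of
genes is a cluster.

The usual notion of xenology depends on the transfers along a whole path, and
\cite{HSW} ends by asking whether edge-labeled trees lead to a similar theory.
For Fitch's xenology relation this was worked out in \cite{GASWH}. We consider
all rules that pass a bounded amount of information along the edges and combine
it at the vertices. We also admit relations of higher arity, such as rooted
triples. The graph classes explained by such rules are those of bounded
clique-width, and the classes of structures are those of bounded partition-width
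\cite{Blu}. Modules are of little help here, since these structures may have only
trivial ones. Is there still a formula that defines an explaining tree?

This question is the obstacle in a well-known problem of logic. Courcelle
\cite{C90} proved that every graph property definable in counting monadic
second-order logic (CMSO) is recognizable, that is, it can be checked with
finitely many states along decompositions. He conjectured the converse for
bounded tree-width. Boja\'nczyk and Pilipczuk \cite{BP16} proved this by defining
tree-decompositions in the logic, and later obtained optimal ones \cite{BP22}.
Boja\'nczyk, Grohe and Pilipczuk \cite{BGP} treated bounded \emph{linear}
clique-width and left bounded clique-width open; see \cite{Boj} for the setting
of general structures. Definable decompositions are also known for finitely
representable matroids of bounded path-width \cite{CGKKO}, and the modular, split
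and bi-join decompositions are definable \cite{CGKKK}. Algorithms that compute
decompositions, such as \cite{HO,KS}, make an unbounded number of successive
choices and do not provide a formula.

We show that the answer is positive for every finite relational signature.
Consequently, recognizability and CMSO-definability coincide on graphs of bounded
clique-width and on structures of bounded partition-width. Unlike
\cite{BP16,BGP}, the proof does not use Simon's factorization theorem. It works
with a submodular function and deals with the splits of order $0,1,\dots,k$ in
turn, spending five parallel refinement steps on each order.

Several ingredients come from earlier work. The contraction of titanic sets is
due to Robertson and Seymour \cite{RS} and to Hlin\v en\'y and Oum \cite{HO}.
Korhonen and Oum \cite{KO} use splits with two titanic sides to compute
branch-width. Our measure of progress resembles the connectivity notion of
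\cite{GGRW}, and the patterns of crossing splits that we meet are relatives of
the flowers and sequential separations of \cite{OSW}. Further credits are given
where they apply.

Section~\ref{sec:prelim} introduces connectivity functions, the logic, and
tree-representations. Section~\ref{sec:conn} constructs definable trees of
optimal width (Theorem~\ref{thm:conn}). In Section~\ref{sec:char} we apply this
to relational structures. We characterize the tree-representable classes
(Theorem~\ref{thm:rep}) and derive the equivalence of recognizability and
definability (Theorem~\ref{thm:main}).

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic Notation}

Ground sets and structures are finite, and $[n]=\{1,\dots,n\}$. Two sets
\emph{overlap} if they intersect and neither contains the other. A
\emph{hierarchy} on $V$ is a family of non-empty, pairwise non-overlapping
subsets, called \emph{clusters}, that includes $V$ and all singletons. We
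identify it with its rooted inclusion tree.

A \emph{split} of $V$ is a partition into two non-empty \emph{sides}. It is
\emph{trivial} if one side is a singleton. Two splits are \emph{compatible} if a
side of one is disjoint from a side of the other. A \emph{tree on $V$} is an
unrooted tree with leaf set $V$ and without vertices of degree two. Its edges
induce splits, and in this way the trees on $V$ correspond to the compatible
families of splits that contain all trivial ones \cite{SS}. Each inner vertex
partitions $V$ into the leaf sets of its \emph{branches}. For $v_0\in V$, the
sides that avoid $v_0$ form a hierarchy on $V\sm\{v_0\}$. Its non-singleton
clusters $X$ correspond to the inner vertices, the branches being $V\sm X$ and
the children of $X$.

\subsection{Connectivity Functions}

A \emph{connectivity system} $(V,f)$ consists of a set $V$ and a function
$f\colon 2^V\to\mathbb N$ with $f(\emptyset)=0$, $f(X)=f(V\sm X)$ and
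\begin{equation}\label{eq:sub}
 f(X\cap Y)+f(X\cup Y)\le f(X)+f(Y).
\end{equation}
Replacing $Y$ by its complement gives
\begin{equation}\label{eq:pos}
 f(X\sm Y)+f(Y\sm X)\le f(X)+f(Y).
\end{equation}
We call $f(X)$ the \emph{order} of $X$ and of the split $\{X,V\sm X\}$. A system
is \emph{$k$-complete} if all its subsets have order at most $k$.

A partition of $V$ yields a \emph{quotient} system. Its elements are the
\emph{parts}, and the order of a set of parts is that of their union. The
\emph{quotients of a tree} are those given by its inner vertices. If a compatible
family of splits is chosen in each quotient of a tree, then adding all of them
gives a new tree, called a \emph{refinement}. Its quotients are quotients of the
old ones.

A tree has \emph{width} at most $k$ if its splits have order at most $k$ and its
quotients are $k$-complete. The least width of a tree is the \emph{branch-width}
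of $(V,f)$. Refining does not increase the width. Hence the minimum is attained
by a tree whose inner vertices have degree three, as in the usual definition.

A set $X$ is \emph{titanic} if, whenever $X$ is the disjoint union of three
possibly empty sets, one of them has order at least $f(X)$. We include a proof of
the following known fact.

\begin{lemma}[\cite{RS,HO}]\label{lem:titanic}
Let $(V,f)$ have branch-width at most $k$. A quotient whose parts are titanic and
have order at most $k$ has branch-width at most $k$.
\end{lemma}
\begin{proof}
It suffices to contract one titanic set $X$, and we may assume $|V|\ge3$. Take a
tree of width at most $k$ with inner degrees three. Each edge cuts it into two
halves. Call a half with leaf set $Z$ \emph{weak} if $f(X\cap Z)<f(X)$.

The leaf sets $Z_1,Z_2$ of two weak halves cannot cover $V$. Otherwise put
$A_i=X\cap Z_i$. By \eqref{eq:pos} we may assume $f(A_1\sm A_2)<f(X)$, and then
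$A_1\sm A_2$, $A_2$ and $\emptyset$ show that $X$ is not titanic. So the
complements of the weak halves intersect pairwise. By the Helly property of
subtrees, some vertex $\rho$ lies in no weak half. If $f(X)=0$, no half is weak
and we take $\rho$ to be an inner vertex.

If $\rho$ is an inner vertex, one of its three branches is not weak. Subdivide
the edge leading to it and attach a new leaf that stands for $X$. If $\rho$ is a
leaf, then $f(X\cap\{\rho\})\ge f(X)>0$, so $\rho\in X$, and we let $\rho$ stand
for $X$. Now remove the other leaves in $X$, prune the tree and suppress vertices
of degree two. Every resulting split has a side $X$ or a side $Z\cup X$, where
$Z$ belongs to a half that is not weak. By \eqref{eq:sub},
$f(Z\cup X)\le f(Z)\le k$.
\end{proof}

The next condition says that only a bounded amount of information crosses a split
of small order.

\begin{definition}
A system $(V,f)$ is \emph{$(k,\tau)$-tame} if for every $Z$ with $f(Z)\le k$ the
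subsets of $Z$ can be divided into at most $\tau$ \emph{types} such that
\[\min\{f(A\cup B),k+1\}=\min\{f(A'\cup B),k+1\}\]
whenever $A,A'\subseteq Z$ have the same type and $B\subseteq V\sm Z$.
\end{definition}
Quotients of a $(k,\tau)$-tame system are again $(k,\tau)$-tame.

\subsection{Definable Trees}

Monadic second-order logic (MSO) quantifies over elements and over sets of
elements. CMSO has in addition the predicates ``$|X|$ is divisible by $p$'' for
fixed integers $p$. Formulas about connectivity systems may use the predicates
``$f(X)\le j$'' for fixed $j$. A formula $\varphi(X;P_1,\dots,P_m)$
\emph{defines} a family $\mc F$ of sets if, for some choice of the sets $P_i$
(the \emph{parameters}), $\mc F$ consists exactly of the sets $X$ satisfying
$\varphi$. It defines a family of splits, or a tree, if it defines the family of
all their sides.

Modular counting lets us address the vertices of a hierarchy. The idea is taken
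from \cite{Boj,CGKKK}.

\begin{lemma}\label{lem:mark}
There is a CMSO formula $\mu(X;P_1,\dots,P_8)$ such that every subfamily $\mc M$
of every hierarchy $\mc C$ equals $\{X\in\mc C\mid\mu(X;P_1,\dots,P_8)\}$ for
suitable parameters.
\end{lemma}
\begin{proof}
Designate a first child of each non-singleton cluster. Divide $\mc M$ into four
families according to the parity of the depth and to being a first child or not.
Consider one of them and call its members marked. No marked cluster has a marked
child, and each non-singleton cluster has an unmarked child.

In $\mathbb Z_2^2$ every non-zero element is a sum of $j$ non-zero elements for
each $j\ge1$, and zero is such a sum for each $j\ge2$. Going down from the root,
we can therefore give each cluster a value that is zero exactly if the cluster is
marked, so that each value is the sum of the values of the children. Encode the
values of the singletons by two sets $P,P'$. A cluster $X$ is then marked if and
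only if $|X\cap P|$ and $|X\cap P'|$ are both even. Let $\mu$ be the disjunction
of four such conditions.
\end{proof}

\begin{lemma}\label{lem:refine}
For every CMSO formula $\varphi$ and every finite list $\Psi$ of MSO formulas
there is a CMSO formula $\varphi'$ with the following property. Suppose that
$\varphi$ defines a tree, and that in each of its quotients some member of $\Psi$
defines a compatible family of splits. Then $\varphi'$ defines the resulting
refinement.
\end{lemma}
\begin{proof}
Use a parameter to fix $v_0$, and represent the inner vertices by the clusters
$X$ avoiding $v_0$. The parts of the quotient at $X$, and their unions, are
definable from $X$. A formula about the quotient therefore translates into a
formula about $(V,f)$ with the additional variable $X$.

It remains to encode the choices made in all quotients at once. One parameter is
described by two families of clusters: those that belong to the parameter at
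their parent, and those $X$ for which $V\sm X$ belongs to the parameter at $X$.
The choice of formula is described by $|\Psi|$ further families.
Lemma~\ref{lem:mark} encodes each of these families by eight subsets of $V$.
\end{proof}

We call such a refinement an \emph{elementary step}. The list $\Psi$ will always
depend only on the constants fixed at that point, and never on the system.

\subsection{Relational Structures and Tree-Representations}

Fix a finite set $\sigma$ of relation symbols with arities in $[d]$, where
$d\ge2$. A \emph{structure} $G$ is a set $V$ with a relation for each
$R\in\sigma$. Graphs, and 2-structures with a fixed set of labels, are examples
with $d=2$. Tuples have length between $1$ and $d$, and classes of structures are
closed under isomorphism.

Two tuples $a,b$ of the same length $n$ \emph{agree over} $W\subseteq V$ if the
following holds for every $R\in\sigma$, every set $I$ of $n$ positions of $R$,
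and every \emph{filling} of the other positions by elements of $W$: placing $a$
on $I$, in order, gives a tuple of $R$ if and only if placing $b$ there does. The
\emph{$X$-classes} are the classes of tuples from $X$ under agreement over
$V\sm X$. Their number is denoted by $\iota(X)$. The \emph{partition-width} of
$G$ is the minimum of $\max_{X\in\mc C}\iota(X)$ over all binary hierarchies
$\mc C$ on $V$. This is a version of the notion in \cite{Blu}. A class of graphs
has bounded partition-width if and only if it has bounded clique-width
\cite{Blu}.

Call the elements of $[t]$ \emph{states}. A \emph{profile} is a partition of
$[n]$, for some $n\in[d]$, with a state attached to each class.

\begin{definition}
A \emph{$t$-state tree} is an unordered rooted tree in which each leaf is labeled
by a map $[d]\to[t]$, each edge by a map $[t]\to[t]$, and each inner vertex by a
map from profiles to $[t]$. The root also carries a set of accepting states for
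each $R\in\sigma$.
\end{definition}

A tuple $a$ of leaves below a vertex $v$ has a state at $v$. If $v$ is a leaf,
apply its map to the length of $a$. Otherwise divide $a$ into \emph{pieces},
which are the subtuples lying below the individual children of $v$. Take the
state of each piece at its child and apply the map of the edge to $v$. This gives
a profile, to which the map of $v$ is applied. The tree is a
\emph{tree-representation} of the structure on its leaves in which $a\in R$ holds
exactly if the state of $a$ at the root is accepting for $R$.

To obtain the relations of \cite{HSW}, make the tree binary and let each edge
record whether it leads to a left or a right child. The state of a pair is set at
its last common ancestor and then passed on unchanged. For Fitch's xenology
relation, the state of a single leaf records whether a transfer edge has been
passed.

An \emph{$s$-colored structure} is a possibly empty structure whose tuples of
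length less than $d$ have colors in $[s]$. A \emph{gluing rule} $\gamma$
specifies, for each $R$, each non-empty proper set $I$ of its positions and each
pair of colors, whether a tuple is put into $R$. The structure $A\otimes_\gamma B$
arises from the disjoint union of $A$ and $B$ by applying this rule to all tuples
that have a subtuple from $A$ on $I$ and a subtuple from $B$ elsewhere.

\begin{definition}\label{def:rec}
A class $\mc L$ of structures is \emph{recognizable} if, for all $s$ and
$\gamma$, the following equivalence on $s$-colored structures has finitely many
classes: $A\equiv A'$ if
$A\otimes_\gamma B\in\mc L\Leftrightarrow A'\otimes_\gamma B\in\mc L$ for all $B$.
\end{definition}

Gluing is a disjoint union followed by a quantifier-free operation. For graphs it
is composed of clique-width operations. Hence a class that is recognizable in the
algebraic sense (VR-recognizable for graphs, QF-recognizable for structures
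\cite{BC,CE}) satisfies Definition~\ref{def:rec}.

\begin{theorem}[\cite{C90,CE}]\label{thm:easy}
The class of models of a CMSO sentence is recognizable in the algebraic sense,
and hence recognizable.
\end{theorem}

\section{Definable Trees for Connectivity Functions}\label{sec:conn}

Call a system \emph{$(q,\ell)$-connected} if each split of order less than $\ell$
has a side with at most $q$ elements. Every system is $(1,0)$-connected, whereas
a $(q,k+1)$-connected system of branch-width at most $k$ has bounded size. Our
aim is to pass from $\ell$ to $\ell+1$ in a bounded number of elementary steps.

\subsection{Tight Sets}

Fix integers $q,\tau\ge1$ and $0\le\ell\le k$. Let $(E,f)$ be a $(k,\tau)$-tame,
$(q,\ell)$-connected system of branch-width at most $k$. Suppose that
$\{N,E\sm N\}$ is a split of order $\ell$ with more than $3q$ elements on each
side. This setting is kept until Proposition~\ref{prop:stage}.

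Cardinalities always count elements of $E$, also when we work in a quotient.
Comparing them with a constant is expressible in a quotient, since parameters can
record the sizes of the parts up to that constant.

Every $X\subseteq N$ with $|X|>q$ has $f(X)\ge\ell$. We call such a set
\emph{tight} if $f(X)=\ell$, and \emph{good} if moreover $|X|>3q$.

\begin{lemma}\label{lem:tight}
Let $X$ and $Y$ be tight.
\begin{enumerate}
\item[(a)] If $|X\cap Y|>q$, then $X\cap Y$ and $X\cup Y$ are tight.
\item[(b)] If $|X\sm Y|>q$ and $|Y\sm X|>q$, then both differences are tight.
\item[(c)] If $X$ is good, then $X$ and $E\sm X$ are titanic.
\end{enumerate}
\end{lemma}
\begin{proof}
In (a) and (b) both sets have order at least $\ell$, and the sum of their orders
is at most $2\ell$ by \eqref{eq:sub} or \eqref{eq:pos}. For (c), divide one side
into three sets. One of them has more than $q$ elements, and so does its
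complement. Its order is thus at least $\ell$.
\end{proof}

A \emph{frame} is a good set $X$ with a partition into at least two
\emph{blocks}, each of which is a singleton or good. Its quotient has the blocks
and $E\sm X$ as parts. By Lemma~\ref{lem:titanic} it has branch-width at most
$k$. Unions of blocks are called \emph{saturated}. A quotient is \emph{attached
to} a saturated set $D$ if
\begin{itemize}
\item its parts are the blocks in $D$ and one or two titanic sets of order at
most $\ell$, and
\item each of its non-trivial splits of order at most $\ell$ has a side contained
in $D$.
\end{itemize}

\subsection{Chains of Tight Sets}

Let $S$ be a good saturated subset of a frame $X$. By Lemma~\ref{lem:tight}(a),
the tight saturated sets $Y$ with $S\subseteq Y\subseteq X$ form a lattice
$\Lambda$ under union and intersection. The \emph{cells} of $(S,X)$ are the
classes of elements of $X\sm S$ that lie in the same members of $\Lambda$. For
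cells, write $D\le D'$ if every member containing $D'$ contains $D$. This is a
partial order, and the members of $\Lambda$ are exactly the unions of $S$ with a
down-set of cells. We identify a set of cells with its union.

\begin{lemma}\label{lem:chain}
One elementary step refines the quotient of $X$ so that each new quotient is
$k$-complete, or attached to $S$, or attached to a cell of $(S,X)$.
\end{lemma}
\begin{proof}
With $S$ and $X$ as parameters, the cells and their order are MSO-definable. Put
$w=2q+2$. Choose a maximal set $\mc K$ of cells that contains no antichain of
$w+1$ cells. By Dilworth's theorem, $\mc K$ is a union of chains
$\mc K_1,\dots,\mc K_w$, which we take as parameters. Assign to each cell $D$ the
sequence of the $2w$ sets
\[\{K\in\mc K_i\mid K\le D\},\qquad \{K\in\mc K_i\mid K\not\ge D\}
\qquad(i\in[w]).\]
Each entry is an initial segment of a chain and grows weakly with $D$. Comparing
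the sequences lexicographically gives a definable total preorder on the cells.

\smallskip\noindent\emph{Cells $D<D'$ have different sequences.}
This is clear if $D'\in\mc K$. Otherwise $D'$ forms an antichain with $w$ cells
of $\mc K$. Divide these into sets $B$ and $B'$ of $q+1$ cells each. Let $I$
consist of $S$ and all cells strictly below a member of the antichain. Both
$I\cup B\cup D'$ and $I\cup B'$ belong to $\Lambda$, so $B\cup D'$ is tight by
Lemma~\ref{lem:tight}(b). Let $Y$ be the least member of $\Lambda$ containing
$B$. By Lemma~\ref{lem:tight}(a), $Y\cup D'\in\Lambda$, and so $D\subseteq Y$.
Thus some cell of $B$ is above or equal to $D$, but not above $D'$, as required.

\smallskip
It follows that the classes of the preorder are antichains and that its initial
segments are down-sets. Call a class \emph{wide} if it has at least $3q+3$ cells.
In all other classes break the ties, using $3q+2$ parameters to number their
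cells. We add the splits given by $S$, by the unions of $S$ with initial segments
of the resulting preorder, and by the single cells of wide classes. They are
compatible and definable. There are four kinds of new quotients.

\smallskip\noindent\emph{Case 1: the blocks in $S$, and $E\sm S$.}
This quotient is attached to $S$.

\smallskip\noindent\emph{Case 2: the blocks in a cell $D$, a set $A\in\Lambda$,
and the complement of $A\cup D\in\Lambda$.}
The last two parts are titanic by Lemma~\ref{lem:tight}(c). A split of order at
most $\ell$ that separates them has a side in $\Lambda$. This side is $A$ or
$A\cup D$, so the split is trivial. The quotient is attached to $D$.

\smallskip\noindent\emph{Case 3: the cells of a wide class $W$, a set
$A\in\Lambda$, and the complement of $A\cup W\in\Lambda$.}
For every set $B$ of cells of $W$ we have $A\cup B\in\Lambda$. To see that the
quotient is $k$-complete, it thus suffices to prove $f(B)\le\ell$. If $W\sm B$
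has at least $q+1$ cells, apply \eqref{eq:pos} to $A\cup B$ and $A\cup(W\sm B)$
and use $f(W\sm B)\ge\ell$. Otherwise choose disjoint sets $B_0,B_1,B_2$ of $q+1$
cells of $W$ with $B_0\subseteq B$. The sets $B\sm B_1$ and $B\sm B_2$ are tight
by what we just proved, and both contain $B_0$. Hence their union $B$ is tight.

\smallskip\noindent\emph{Case 4: the blocks in a cell $D$ of a wide class, and
$E\sm D$.}
By Case 3, $f(D)\le\ell$. We must show that $E\sm D$ is titanic. If it is divided
into three sets, one of them, say $Y$, has more than $q$ elements. Suppose
$f(Y)<f(D)$. Then $Z=E\sm Y$ has at most $q$ elements and contains $D$. Take a set
$B$ of $q+1$ cells of the class that avoid $Z$. We have $f(D\cup B)\le\ell$ by
Case 3. Both $Z\cup B$ and its complement have more than $q$ elements, so
$f(Z\cup B)\ge\ell$. Now \eqref{eq:sub}, applied to $Z$ and $D\cup B$, gives
$f(D)\le f(Z)=f(Y)$, a contradiction.
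\end{proof}

\subsection{Solid Sets}

Lemma~\ref{lem:tight} gives little control over tight sets that overlap in few
elements. We now single out tight sets for which this cannot happen. They play
the role of modules.

\begin{definition}
A tight set $X$ is \emph{solid} if $|X|>4q$ and there is no tight $Y\subseteq X$
with $0<|X\sm Y|\le3q$.
\end{definition}

\begin{lemma}\label{lem:solid}
Let $X$ be solid, and let $Y$ be a tight set with $|Y|>2q$ that intersects $X$.
Then $|X\cap Y|>q$, and either $X\subseteq Y$ or $|X\sm Y|>3q$. If $Y$ is solid,
then so is $X\cup Y$.
\end{lemma}
\begin{proof}
If $|X\cap Y|\le q$, then $X\sm Y$ is tight by Lemma~\ref{lem:tight}(b), although
$X$ is solid. Thus $|X\cap Y|>q$, and $X\cap Y$ is tight. This gives the second
assertion. Now let $Y$ be solid. The set $X\cup Y$ is tight. A tight subset that
misses at most $3q$ of its elements meets each of $X$ and $Y$ in more than $q$
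elements, and hence in a tight set. It therefore contains both.
\end{proof}

Let $\mc S$ consist of $N$, its singletons, and all solid sets that overlap no
solid set. This is a hierarchy on $N$, and it is MSO-definable from $N$. Each
non-singleton $X\in\mc S$ is a frame whose blocks are its children. A saturated
subset of such a frame is \emph{plain} if it contains no solid saturated set other
than a block.

\begin{lemma}\label{lem:plain}
Let $X\in\mc S$ be a frame that has a good saturated proper subset. Then it has
such a subset $S$ for which $S$ and all cells of $(S,X)$ are plain.
\end{lemma}
\begin{proof}
Let $\mc O$ be the family of solid saturated sets other than $X$ and the blocks.
If $\mc O$ is empty, any choice of $S$ works. Assume that it is not.

Each $W\in\mc O$ overlaps some solid set $Y$, since $W\notin\mc S$. Every such
$Y$ lies in $\mc O$, because it overlaps $W$ but overlaps neither $X$ nor a
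block. Consider a connected component of the overlap graph on $\mc O$. Its union
$K$ is solid by Lemma~\ref{lem:solid}. Suppose that a solid set $Y$ overlaps $K$.
Then $Y$ is not in the component, so it overlaps no member. As $Y\not\subseteq K$,
it contains every member that it meets. By connectedness it contains $K$, a
contradiction. Hence $K\in\mc S$, which forces $K=X$. We conclude:
\begin{quote}
$(*)$\quad If $D\subsetneq X$ contains a member of $\mc O$, then there are
overlapping $W,Y\in\mc O$ with $W\subseteq D$ and $Y\not\subseteq D$.
\end{quote}

Take an inclusion-maximal $M\in\mc O$ and a set $M'\in\mc O$ that overlaps it.
Their union is solid and therefore equals $X$. By Lemmas~\ref{lem:solid} and
\ref{lem:tight}(b), the set $S=X\sm M=M'\sm M$ is good. If $S$ is not plain, apply
$(*)$ to it. The set $Y$ meets $M$, so $M\cup Y$ is solid. It contains $W\cap Y$
and misses $W\sm Y$, and thus lies strictly between $M$ and $X$. This contradicts
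the choice of $M$.

Suppose that a cell $D$ is not plain, and take $W,Y$ from $(*)$. Choose
$A\in\Lambda$ disjoint from $D$ with $A\cup D\in\Lambda$. If $Y$ meets $A$, then
$|Y\cap A|>q$ by Lemma~\ref{lem:solid}, so $A\cup Y\in\Lambda$. Otherwise $Y$
meets $A\cup D$ without being contained in it. Then $|Y\sm(A\cup D)|>3q$, and
Lemma~\ref{lem:tight}(b) gives $(A\cup D)\sm Y\in\Lambda$. In both cases a member
of $\Lambda$ separates $W\cap Y$ from $W\sm Y$. This is impossible, since both
sets lie in one cell.
\end{proof}

\begin{lemma}\label{lem:peel}
Let $U$ be a good saturated subset of a plain set, and suppose that $U$ is not a
block. Regard $U$ as a frame with the blocks it contains. Then $U$ has a good
saturated subset $S'$ that is a block or has at most $6q$ elements, and such that
every cell of $(S',U)$ has at most $3q$ elements.
\end{lemma}
\begin{proof}
Start with $U_0=U$. As long as $|U_j|>6q$ and $U_j$ is not a block, $U_j$ is not
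solid. It then has a good subset $U_{j+1}$ with $0<|U_j\sm U_{j+1}|\le3q$. The
non-singleton blocks in $U_j$ are solid, so they lie in $U_{j+1}$ by
Lemma~\ref{lem:solid}. Thus $U_{j+1}$ is saturated. Let $S'$ be the last set
obtained. Each cell of $(S',U)$ is contained in one of the differences
$U_j\sm U_{j+1}$.
\end{proof}

\subsection{Maximal Tight Sets}

The maximal tight subsets of a plain set can still intersect each other. We make
them disjoint at a bounded loss for each. This is the only use of tameness. Put
$c=(2\tau+1)q\ge3q$.

\begin{lemma}\label{lem:disjoint}
Let $D$ be a saturated subset of a frame $X$. Let $\mc U$ be the family of those
inclusion-maximal tight saturated subsets of $D$ that have more than $2c$
elements. There are pairwise disjoint good saturated sets $U^\circ\subseteq U$,
for $U\in\mc U$, with $|U\sm U^\circ|\le c$. Their family is defined by a fixed
MSO formula in any quotient attached to $D$.
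\end{lemma}
\begin{proof}
By Lemma~\ref{lem:tight}(a), distinct members of $\mc U$ share at most $q$
elements.

Let $Z$ be saturated with $f(Z)\le k$. We claim that the members $U\in\mc U$ with
$|U\sm Z|>q$ have at most $\tau$ different intersections with $Z$. Let $U,U'$ be
two of them such that $U\cap Z$ and $U'\cap Z$ have the same type. Then
$(U'\cap Z)\cup(U\sm Z)$ is tight and shares more than $q$ elements with $U$. By
Lemma~\ref{lem:tight}(a) and maximality it is contained in $U$. So
$U'\cap Z\subseteq U\cap Z$, and equality follows by symmetry. This proves the
claim.

The quotient of $X$ has branch-width at most $k$. Rooting an optimal tree at
$E\sm X$ gives a binary hierarchy on the blocks whose clusters have order at most
$k$. For $U\in\mc U$, choose a cluster $Z_U$ of minimum cardinality with
$|U\sm Z_U|\le q$. List $\mc U$ by non-increasing $|Z_U|$, and let $U^\circ$
consist of the elements of $U$ that lie in no earlier member.

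If $Z_U$ is a block, then it has more than $q$ elements and lies in $U$. It thus
meets no other member, and $|U\sm U^\circ|\le q$. Otherwise let $Z_1,Z_2$ be its
children. Every earlier $U'$ has $|U'\sm Z_i|>q$, because $|Z_i|<|Z_{U'}|$. By the
claim, the earlier members have at most $\tau$ different intersections with
$Z_i$, and each of these contains at most $q$ elements of $U$. Hence
$|U\sm U^\circ|\le2\tau q+q=c$. In particular $|U^\circ|>c\ge3q$. Removing the
earlier members from $U$ one at a time and applying Lemma~\ref{lem:tight}(b)
shows that $U^\circ$ is good.

Each element of $U\sm U^\circ$ lies in $(U')^\circ$ for exactly one earlier $U'$.
We can therefore color $\mc U$ greedily with $c+1$ colors so that $U$ differs in
color from all these $U'$. Let $P_i$ be the union of the sets $U^\circ$ of color
$i$. Then $U\cap P_i=U^\circ$ if $U$ has color $i$, and $|U\cap P_i|\le c$
otherwise. The required family thus consists of the sets $U\cap P_i$ with
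$U\in\mc U$ and $|U\cap P_i|>c$. This is an MSO definition with the parameters
$D,P_1,\dots,P_{c+1}$ and those that record sizes.
\end{proof}

\subsection{Construction of the Tree}

\begin{proposition}\label{prop:stage}
Let $q,\tau\ge1$ and $0\le\ell\le k$. Let $(E,f)$ be a $(k,\tau)$-tame,
$(q,\ell)$-connected system of branch-width at most $k$ with $|E|\ge3$. Five
elementary steps turn the star on $E$ into a tree in which every quotient is
$k$-complete, or is $((4\tau+2)q,\ell+1)$-connected and has branch-width at most
$k$.
\end{proposition}
\begin{proof}
Note that $(4\tau+2)q=2c\ge6q$. If no split of order $\ell$ has more than $3q$
elements on both sides, the star itself has the required property. Otherwise we
proceed as follows.

\emph{Step 1.} Add one such split, given by a parameter. The two new quotients
are treated in the same way, so we consider one side $N$.

\emph{Step 2.} Add the splits given by $\mc S$. The quotients are now those of the
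frames in $\mc S$.

\emph{Step 3.} If a frame has no good saturated proper subset, its quotient is
$(3q,\ell+1)$-connected and is left alone. In every other frame apply
Lemma~\ref{lem:chain} with the set $S$ from Lemma~\ref{lem:plain}. Each resulting
quotient is $k$-complete or attached to a plain set.

\emph{Step 4.} In each of the quotients attached to a plain set $D$, add the
splits given by the sets $U^\circ$ of Lemma~\ref{lem:disjoint}. We obtain the
quotients of those $U^\circ$ that are not blocks, and at most one further
quotient, in which every $U^\circ$ is a single part. A non-trivial split of order
at most $\ell$ of this last quotient has a side $W\subseteq D$. If $|W|>2c$, then
$W$ is tight and lies in some $U\in\mc U$, so it consists of at most $c+1$ parts.
This quotient is therefore $(2c,\ell+1)$-connected.

\emph{Step 5.} In each frame $U^\circ$ apply Lemma~\ref{lem:chain} with the set
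$S'$ from Lemma~\ref{lem:peel}. Each resulting quotient is $k$-complete or
attached to a set of at most $6q$ blocks. In the latter case it is
$(6q,\ell+1)$-connected.

In a final quotient that is not $k$-complete, each part is a singleton, a good
set, the complement of a good set, or one of the titanic sets provided by
Lemma~\ref{lem:chain}. All these sets are titanic and have order at most $k$.
Lemma~\ref{lem:titanic} gives the bound on the branch-width.
\end{proof}

Iterating the proposition yields our first main result.

\begin{theorem}[Definable trees of optimal width]\label{thm:conn}
For all $k$ and $\tau$ there is a CMSO formula that defines, in every
$(k,\tau)$-tame connectivity system of branch-width at most $k$, a hierarchy in
which every union of children of a cluster has order at most $k$.
\end{theorem}
\begin{proof}
For $|V|\le2$ there is only one hierarchy, so let $|V|\ge3$. Put
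$q_\ell=(4\tau+2)^\ell$. We construct trees $T_0,\dots,T_{k+1}$ such that each
quotient of $T_\ell$ is $k$-complete, or is $(q_\ell,\ell)$-connected and has
branch-width at most $k$. Let $T_0$ be the star. Obtain $T_{\ell+1}$ by applying
Proposition~\ref{prop:stage} simultaneously to all quotients of $T_\ell$ that are
not $k$-complete.

A tree with inner degrees three has an edge with at least a third of the leaves on
each side. Hence a quotient of $T_{k+1}$ that is not $k$-complete has at most
$3q_{k+1}$ parts. One more elementary step refines it by a tree of width at most
$k$, whose splits are listed in the parameters. The result is a tree on $V$ of
width at most $k$, reached in $5(k+1)+1$ elementary steps. By
Lemma~\ref{lem:refine} it is defined by a formula that depends only on $k$ and
$\tau$. Finally, fix $v_0\in V$ and take the sides avoiding $v_0$ together with
$\{v_0\}$ and $V$.
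\end{proof}

Clusters with many children cannot be avoided in this theorem: for $f=0$, no fixed
formula defines a binary hierarchy on arbitrarily large sets, since the result is
invariant under all permutations that preserve the parameters.

\section{Characterization of Tree-representable Systems of Relations}
\label{sec:char}

\subsection{A Connectivity Function for Relational Structures}

To apply Theorem~\ref{thm:conn} we need a connectivity function that is bounded
exactly when $\iota$ is. For graphs, the cut-rank of Oum and Seymour \cite{OS}
serves this purpose. For higher arities we replace the adjacency matrix by a
Hessian.

Let $G$ be a structure on $V$. Take a variable $x_{v,R,i}$ for each $v\in V$, each
$R\in\sigma$ and each position $i$ of $R$, and put
\[p_G=\sum_{R\in\sigma}\ \sum_{a\in R}\ \prod_i x_{a_i,R,i}.\]
Let $H$ be the matrix of second partial derivatives of $p_G$, over the field of
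rational functions with rational coefficients. Define $f_G(X)$ as the rank of the
submatrix of $H$ whose rows are the variables of elements of $X$ and whose columns
are the other variables. Since $H$ is symmetric, the standard inequality
\[\rk H[I\cap I',J\cup J']+\rk H[I\cup I',J\cap J']\le\rk H[I,J]+\rk H[I',J']\]
shows that $(V,f_G)$ is a connectivity system.

The following estimate is close to the variable reduction used in polynomial
identity testing \cite{BMS}.

\begin{lemma}\label{lem:jacobi}
Let $K$ be a field of characteristic zero. If polynomials in $K[z_1,\dots,z_n]$ of
degree at most $d$ have a Jacobian matrix of rank $\rho$, then their linear span
has dimension at most $(d+1)^\rho$.
\end{lemma}
\begin{proof}
Take a non-zero $\rho\times\rho$ minor $\Delta$. After renumbering and translating
the variables, it uses the columns $z_1,\dots,z_\rho$ and has $\Delta(0)\ne0$. By
Cramer's rule there are polynomials $c_{ij}$ such that every $h$ in the span
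satisfies
\[\Delta\,\partial_i h=\sum_{j\le\rho}c_{ij}\,\partial_jh\qquad(i>\rho).\]
Grade the polynomials by their total degree in $z_{\rho+1},\dots,z_n$. Let $e$ be
the least degree occurring in some fixed $h\ne0$. If $e\ge1$, then for some
$i>\rho$ the left side has a non-zero term of degree $e-1$, whereas all terms on
the right have degree at least $e$. Thus $e=0$. Setting $z_{\rho+1},\dots,z_n$ to
zero is therefore injective on the span, and the bound follows.
\end{proof}

\begin{proposition}\label{prop:hessian}
There are non-decreasing functions $\beta$ and $\tau$, depending only on $\sigma$,
such that the following hold for every structure $G$.
\begin{enumerate}
\item[(a)] $f_G(X)\le\beta(\iota(X))$ and $\iota(X)\le\beta(f_G(X))$ for all
$X\subseteq V$.
\item[(b)] For each $j$, the condition $f_G(X)\le j$ is expressed by a first-order
formula about $(G,X)$ that does not depend on $G$.
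\item[(c)] $(V,f_G)$ is $(k,\tau(k))$-tame for every $k$.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) Write $x$ for the variables of $X$ and $y$ for the others. Let $M$ be the
matrix of coefficients of $p_G$ whose rows are the non-constant monomials in $x$
and whose columns are the non-constant monomials in $y$, all of degree less than
$d$. Its entries are $0$ and $1$. Let $m$ be its rank.

A non-zero row corresponds to a symbol $R$, a proper set $I$ of its positions and a
tuple from $X$ placed on $I$. It lists the fillings from $V\sm X$ that give a tuple
of $R$. Hence $m\le|\sigma|2^d\iota(X)$. Conversely, $M$ has at most $2^m$ distinct
rows. The $X$-class of a tuple is determined by its length, by the relations that
contain it, and by its at most $|\sigma|2^d$ rows. So $\iota(X)$ is bounded in
terms of $m$.

A rank factorization of $M$ gives
\[p_G=p_0(x)+p_1(y)+\sum_{j=1}^m a_j(x)\,b_j(y),\]
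where the $a_j$ are linearly independent, and so are the $b_j$. The submatrix that
defines $f_G(X)$ is $J_a^{\mathsf T}J_b$, where $J_a$ and $J_b$ are the Jacobian
matrices. Hence $f_G(X)\le m$. Let $\rho=\rk J_a$. Lemma~\ref{lem:jacobi} gives
$m\le(d+1)^\rho$. The polynomials $\sum_j(\partial a_j/\partial x_i)\,b_j(y)$ span
a space of dimension $\rho$ over $K=\mathbb Q(x)$, and their Jacobian matrix with
respect to $y$ is $J_a^{\mathsf T}J_b$. Applying the lemma again gives
$\rho\le(d+1)^{f_G(X)}$. This proves (a).

(b) Setting the variables of all elements outside $W\subseteq V$ to zero turns
$p_G$ into the polynomial of the induced substructure $G[W]$, and cannot increase
ranks. A non-zero $j\times j$ minor of $H$ has a monomial of degree at most
$j(d-2)$. It stays non-zero if $W$ contains the elements that occur in this
monomial and in the rows and columns of the minor. Therefore
\begin{equation}\label{eq:local}
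f_G(X)\ge j\iff f_{G[W]}(X\cap W)\ge j\text{ for some $W$ with }|W|\le jd.
\end{equation}
The right side is a first-order condition.

(c) Let $f_G(Z)\le k$ and $A\subseteq Z$. Consider a sequence of at most $(k+1)d$
distinct elements of $Z$. Its \emph{description} records which entries lie in $A$,
and the $X$-class, for $X=Z$, of each tuple formed from its entries. Let the type of
$A$ be the set of descriptions that occur. By (a), the number of types is bounded
in terms of $k$.

Let $A,A'$ have the same type, let $B\subseteq V\sm Z$, and let $|W|\le(k+1)d$.
Replace $W\cap Z$ by a sequence whose description for $A'$ is that of $W\cap Z$ for
$A$. This gives a set $W'$ and an isomorphism from $G[W]$ to $G[W']$ that maps
$(A\cup B)\cap W$ to $(A'\cup B)\cap W'$. Tameness follows from \eqref{eq:local}
and symmetry.
\end{proof}

The two most familiar connectivity functions of this kind are covered as well.

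\begin{corollary}
The conclusion of Theorem~\ref{thm:conn} holds for the cut-rank function of graphs
of rank-width at most $k$, with a formula that uses only adjacency. It also holds
for the function $f(X)=r(X)+r(V\sm X)-r(V)$ of matroids representable over a fixed
finite field, when $f$ has branch-width at most $k$, with a formula that uses only
independence.
\end{corollary}
\begin{proof}
The cut-rank $f$ over $\mathrm{GF}(2)$ satisfies \eqref{eq:local} with $d=2$, and
$\iota(Z)\le2^{f(Z)}+2$. So the proofs of (b) and (c) apply.

In a matroid, $f(X)\le j$ says that the union of a basis of $X$ and a basis of
$V\sm X$ becomes independent after deleting at most $j$ elements. For tameness, fix
a representation, let $f(Z)\le k$, and put $\bar Z=V\sm Z$ and
$\Gamma=\langle Z\rangle\cap\langle\bar Z\rangle$. Then $\dim\Gamma=f(Z)$. For
$A\subseteq Z$ let $\alpha(A)=r(A)+r(Z\sm A)-r(Z)\ge0$, and define $\bar\alpha$ on
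$\bar Z$ likewise. For $B\subseteq\bar Z$,
\[f(A\cup B)=\alpha(A)+\bar\alpha(B)+f(Z)-\dim(\langle A\rangle\cap\langle B\rangle)
-\dim(\langle Z\sm A\rangle\cap\langle\bar Z\sm B\rangle).\]
Both intersections lie in $\Gamma$. Thus $\langle A\rangle\cap\Gamma$,
$\langle Z\sm A\rangle\cap\Gamma$ and $\min\{\alpha(A),2k+1\}$ can serve as the type
of $A$.
\end{proof}

\subsection{From Hierarchies to Tree-Representations}

A cluster may have arbitrarily many children, and yet a single label has to describe
how they interact. The next lemma shows that this is possible. A related statement
for graphs underlies the comparison of rank-depth and shrub-depth in \cite{DKO}.

\begin{lemma}\label{lem:color}
For every $s$ there is a $t$ with the following property. Let $X\subseteq V$ be
partitioned into \emph{children} so that every union $U$ of children has
$\iota(U)\le s$. Then the tuples that lie within single children can be colored with
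$t$ colors such that
\begin{enumerate}
\item[(a)] the color of a tuple in a child $C$ depends only on $C$ and its
$C$-class, and
\item[(b)] the $X$-class of a tuple from $X$ depends only on the partition of its
positions into pieces and on the colors of the pieces.
\end{enumerate}
\end{lemma}
\begin{proof}
We color tuples of different lengths separately, with different colors. Call tuples
$a$ in $C$ and $b$ in $C'\ne C$ \emph{similar} if they agree over $V\sm(C\cup C')$.

Consider $m$ pairwise dissimilar tuples from distinct children. We claim that
$m\le d(s+1)^3+2$. Suppose not. For each pair fix a filling that witnesses
dissimilarity, and choose $s+1$ of the tuples at random. The filling for two given
choices meets the child of a given third one with probability at most $d/(m-2)$. So
there is a choice for which this never happens. The union $U$ of the chosen children
then has $\iota(U)>s$, a contradiction.

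Choose maximal families $F_1,\dots,F_d$ of this kind one after another, each from the
children not used before. Only boundedly many children are used. A tuple in a used
child $C$ is colored by $C$ and its $C$-class. Every other tuple is similar to some
member of each $F_i$. We color it by the list of the first such members, in fixed
orders of the $F_i$. Then (a) holds.

Two tuples of the same color, in children $C$ and $C'$ that may coincide, agree over
$V\sm(C\cup C')$. This is clear for used children. In the other case, a filling has
fewer than $d$ entries, so it avoids the child of one of the $d$ listed tuples. On
this filling both tuples behave like the listed one. Consequently the $X$-class of a
tuple does not change when one piece is replaced by a tuple of the same color that
lies in the same child, or in a child containing no piece.

Call a color \emph{frequent} if it occurs in at least $3d$ children. Subdivide every
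other color according to the child. The number of colors remains bounded. Now let $a$
and $b$ have the same partition into pieces, with the same colors. Together they meet
at most $2d$ children. Replace their pieces of frequent color by tuples of these
colors in distinct further children, using the same replacements for $a$ and $b$.
Each remaining piece of $a$ lies in the same child as the corresponding piece of $b$
and can be replaced by it. This proves (b).
\end{proof}

We say that a list of formulas defines a $t$-state tree if it defines its hierarchy
and, for each label, the family of clusters that carry it. The label of an edge is
stored at its lower end.

\begin{theorem}[Tree-representable classes]\label{thm:rep}
For a class $\mc G$ of structures the following statements are equivalent.
\begin{enumerate}
\item For some $t$, every $G\in\mc G$ has a $t$-state tree-representation.
\item $\mc G$ has bounded partition-width.
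\item The systems $(V,f_G)$, $G\in\mc G$, have bounded branch-width.
\item For some $t$, a fixed list of CMSO formulas over $\sigma$ defines in every
$G\in\mc G$ a $t$-state tree-representation of $G$.
\end{enumerate}
\end{theorem}
\begin{proof}
$(1)\Rightarrow(2)$. Refine the hierarchy of the tree to a binary one. Each
non-singleton cluster $X$ is the set of leaves below some children of a vertex $v$.
The computation of a state depends on the subtuple from $X$ only through its
positions and its profile at $v$. Tuples from $X$ with the same profile therefore
agree over $V\sm X$, which bounds $\iota(X)$.

$(2)\Rightarrow(3)$. This is Proposition~\ref{prop:hessian}(a).

$(3)\Rightarrow(4)$. Let $k$ bound the branch-width. By Theorem~\ref{thm:conn} and
Proposition~\ref{prop:hessian}, a fixed formula over $\sigma$ defines a hierarchy in
which each union $U$ of children of a cluster has $\iota(U)\le s:=\beta(k)$. Take
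$t\ge s$ as in Lemma~\ref{lem:color}. For each cluster $X$, number the $X$-classes by
states. Label the edge from $C$ to its parent $X$ by the map from $C$-classes to
colors in part (a) of the lemma. Label $X$ by the map from profiles to $X$-classes in
part (b). Unused arguments get arbitrary values. Label each leaf by the classes of
its constant tuples.

By induction, the state of a tuple at $X$ is its $X$-class. The $V$-class of a tuple
determines which relations contain it, and this gives the accepting states. The
labels come from a fixed finite set, so they are definable by Lemma~\ref{lem:mark}.

The implication $(4)\Rightarrow(1)$ is immediate.
\end{proof}

\subsection{Recognizability and Definability}

It remains to run a finite automaton on the tree that we have defined. This follows
Courcelle's treatment of unordered trees \cite{C90}.

\begin{proposition}\label{prop:sentence}
Let $\mc L$ be recognizable and let $s\ge1$. There is a CMSO sentence whose models all
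belong to $\mc L$ and include all members of $\mc L$ of partition-width at most $s$.
\end{proposition}
\begin{proof}
Take $t$ and the formulas that Theorem~\ref{thm:rep}(4) provides for the class of all
structures of partition-width at most $s$. The finitely many structures with at most
one element can be treated separately.

A \emph{forest} is a non-empty multiset of $t$-state trees without accepting states,
each with an additional labeled edge above its root. A \emph{context} $C$ is a
$t$-state tree with a distinguished inner vertex, which may be childless. Attaching a
forest $F$ at that vertex gives a $t$-state tree $C[F]$. Write $F\approx F'$ if, for
all contexts $C$, the structures represented by $C[F]$ and $C[F']$ are both in $\mc L$
or both outside $\mc L$. This equivalence is preserved by taking unions of forests,
and by attaching a forest to a new vertex with an edge above it.

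We claim that $\approx$ has finitely many classes. Color each tuple of leaves of $F$
by its profile. Whether such a tuple lies in a relation of $C[F]$ is a function
$\eta_C$ of its profile, and there are finitely many possible functions $\eta$. Let
$A_{F,\eta}$ be the colored structure that $\eta$ produces on the leaves of $F$.

Color a tuple $b$ of leaves of $C$ by a table. For each $R$, each set $I$ of positions
and each profile, the table tells whether a tuple is in $R$ if it has a subtuple from
the forest with this profile on $I$, and $b$ elsewhere. Neither the tables nor the
relations among the leaves of $C$ depend on the forest. They form a colored structure
$B_C$. The number of colors is bounded, and $C[F]$ represents
$A_{F,\eta_C}\otimes_\gamma B_C$, where the fixed rule $\gamma$ looks up the profile in
the table. Hence $F\approx F'$ whenever $A_{F,\eta}\equiv A_{F',\eta}$ for all $\eta$.
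The claim follows from recognizability.

The classes of $\approx$ form a finite commutative semigroup under union. So there are
$n_0,p\ge1$ with $(n+p)\xi=n\xi$ for all classes $\xi$ and all $n\ge n_0$. The class of
the forest below a vertex is thus determined by the number of its trees in each class,
where numbers from $n_0$ on matter only modulo $p$.

Our sentence asserts that there are parameters for which the following hold.
\begin{enumerate}
\item The formulas define a $t$-state tree with leaf set $V$.
\item This tree represents the given structure.
\item The clusters other than $V$ can be labeled by classes of $\approx$ so that each
class is the one computed from the labels of the cluster and the classes of its
children. The forest below the root, with the labels of the root, yields a member of
$\mc L$.
\end{enumerate}
By Lemma~\ref{lem:mark} we may quantify over labelings of the clusters by a fixed
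finite set. For (2), we quantify over a tuple and then over the states of its
subtuples at all clusters that meet it. For (3), we count the children of a cluster
that have a given label by counting a set that has exactly one element in each of them
and no other elements. All three conditions are therefore expressible in CMSO.
Together they imply $G\in\mc L$. If $G\in\mc L$ has partition-width at most $s$, then
suitable parameters exist by Theorem~\ref{thm:rep}.
\end{proof}

Proposition~\ref{prop:sentence} and Theorem~\ref{thm:easy} together give our main
theorem.

\begin{theorem}[Recognizability equals definability]\label{thm:main}
Let $\mc L$ be a class of relational structures of bounded partition-width. The
following statements are equivalent.
\begin{enumerate}
\item $\mc L$ is recognizable in the sense of Definition~\ref{def:rec}.
\item $\mc L$ is recognizable in the algebraic sense.
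\item $\mc L$ is the class of models of a CMSO sentence.
\end{enumerate}
In particular, a class of graphs of bounded clique-width is VR-recognizable if and only
if it is definable in CMSO with quantification over vertices and sets of vertices.
\end{theorem}

\section{Concluding Remarks}

Two features of the theory in \cite{HSW} have different fates when edge labels and
general finite-state rules are admitted. The possibility of describing an explaining
tree in terms of the relations survives in full. Uniqueness does not: our tree depends
on parameters, need not be the tree that generated the data, and may use more states
than that tree. For a specific model of gene evolution it remains a separate task to
decide which clusters are shared by all explanations.

Tameness was needed only in Lemma~\ref{lem:disjoint}. Without it, maximal tight sets
can intersect as densely as the lines of a large projective plane. We leave open
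whether Theorem~\ref{thm:conn} holds for all connectivity functions, and in particular
for all matroids.

\end{document}
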